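\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\WF}{\operatorname{WF}_h}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\cinf}{C^\infty}
\newcommand{\del}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\nh}{\tfrac{n}{2}}
\newcommand{\ty}{\tilde y}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\abs}[1]{\left|#1 \right|}
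\newcommand{\brak}[1]{\langle #1 \rangle}

\begin{document}

\title[Failure of the fractal Weyl law]{Failure of the fractal Weyl law for
asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension at least three, we construct asymptotically hyperbolic
manifolds of curvature arbitrarily close to $-1$ whose trapped sets have
dimension greater than one, but which have a bounded number of resonances per
unit frequency in every strip. This disproves the fractal Weyl conjecture for
asymptotically hyperbolic manifolds. The construction also shows that a
non-elementary negatively curved manifold can have arithmetic length spectrum.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the density of resonances near the critical line
for an \emph{even asymptotically hyperbolic manifold} $(X,g)$ of dimension
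$n+1$. Such a manifold is connected and complete, and outside a compact set it
has the form $(0,x_0)\times\Sigma$, with $\Sigma$ closed and
\begin{equation}\label{ah.metric}
g = \frac{dx^2 + g_\Sigma(x^2)}{x^2}.
\end{equation}
Here $g_\Sigma(\cdot)$ is a family of metrics on $\Sigma$ that is smooth up to
$0$. Compact perturbations of convex cocompact hyperbolic manifolds are
examples. So are the manifolds with warped-product ends of Borthwick--Philipp
\cite{BP}, for which the family $g_\Sigma$ is constant.

By \cite{MM,Gui}, the operator $R_g(s) := (\Delta - s(n-s))^{-1}$ continues
meromorphically to $\bbC$. We write $\calR_g$ for its set of poles, each listed
as often as the rank of its residue. The local counting function in a strip of
width $\beta$ is
\[
N_g(k,\beta) := \#\left\{\zeta\in\calR_g:\> \re\zeta \ge \nh-\beta,\
k\le \im\zeta\le k+1\right\}.
\]
The \emph{trapped set} $K\subset S^*X$ is the union of the bounded orbits of
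the geodesic flow. It is compact, and it is a hyperbolic set if $g$ is
negatively curved.

In large disks, the resonance count is bounded with the exponent $\dim X$ when
the ends are of warped-product type \cite{BP} or real-analytic \cite{Jez}. In
strips, the relevant dimension is that of $K$. This was discovered by
Sj\"ostrand \cite{Sj} and developed in \cite{Zw99,GLZ,SZ,NSZ}. In our setting,
Datchev--Dyatlov \cite{DD} proved that if $K$ is hyperbolic, with upper
Minkowski dimension $2\nu+1$, then
\begin{equation}\label{fw.upper}
N_g(k,\beta) = O(k^{\nu+\vep})
\end{equation}
for all $\beta,\vep>0$. The \emph{fractal Weyl conjecture} (see
Lu--Sridhar--Zworski \cite{LSZ} and the surveys \cite{Non}, \cite[\S3.4]{Zw17})
asserts that the exponent in such bounds is attained once the strip is wide
enough. In a weak, averaged form, it predicts that for large $\beta$,
\begin{equation}\label{fw.conj}
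\limsup_{r\to\infty}\frac{1}{\log r}\,\log \sum_{k=1}^{r} N_g(k,\beta) = 1+\nu.
\end{equation}
There is substantial numerical evidence for the conjecture in two dimensions.
The improvements of \eqref{fw.upper} by Naud \cite{Naud} and Dyatlov
\cite{Dy19} concern narrow strips and do not conflict with it. Accidental
degeneracies can lower the count in Walsh-quantized toy models \cite{NZ,Non},
but we know of no earlier counterexample for a Laplacian.

We say that $K$ is of \emph{product type} if it is contained in an embedded
Lagrangian submanifold $\Lambda\subset S^*X$ which is locally the graph of a
differential $du$. Then $\abs{du}=1$, so the metric has local product
decompositions $g = du^2+g_u$ in which the trapped geodesics are normal to the
cross-sections. Our first result is that the dimension of such a set has no
effect on the order of the resonance count.

\begin{theorem}\label{count.thm}
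Let $(X,g)$ be even asymptotically hyperbolic. Suppose that $K$ is hyperbolic
and of product type, and that closed orbits are dense in $K$. Then for every
$\beta>0$,
\[
N_g(k,\beta) = O(1)\quad\text{as }k\to\infty.
\]
\end{theorem}

The hypothesis concerns the entire trapped set. This contains a closed geodesic
in every nontrivial free homotopy class and is invariant under time reversal, so
it is not evident that it can be both fractal and of product type. To state our
examples, let $\Theta(\ell_1,\ell_2,\ell_3)$ be the metric graph with two
vertices, joined by three edges of lengths $\ell_i$.

\begin{theorem}\label{main.thm}
Let $n\ge2$ and $0<\vep\le\frac1{10}$. For all sufficiently large
$\ell_1,\ell_2,\ell_3$ there exist a Schottky manifold
$X=\Gamma\backslash\bbH^{n+1}$ and a smooth metric $g$ on $X$, hyperbolic
outside a compact set and with sectional curvatures in $[-1-\vep,-1+\vep]$,
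such that:
\begin{enumerate}
\item The geodesic flow on $K$ is conjugate, with the same time parameter, to
the geodesic flow of $\Theta(\ell_1,\ell_2,\ell_3)$.
\item The Hausdorff dimension of $K$ satisfies
\[
\dim_H K \ge 1+\frac{2\log 2}{(1+\vep)\max_i\ell_i}.
\]
\item For every $\beta>0$ we have $N_g(k,\beta)=O(1)$ as $k\to\infty$.
\end{enumerate}
The same statement holds with warped-product ends in place of hyperbolic ends.
\end{theorem}

Thus \eqref{fw.conj} fails for every $\beta$, whether $\nu$ is defined by the
Minkowski or the Hausdorff dimension. The examples are not generic, and we make
no claim about surfaces or metrics of constant curvature.

Part (1) has a consequence of independent interest. Dal'Bo \cite{Dal} showed
that the geodesic flow of a non-elementary negatively curved manifold is
topologically mixing on its non-wandering set if and only if the lengths of
closed geodesics generate a dense subgroup of $\bbR$. This is known to hold for
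surfaces, in constant curvature, and in the presence of a cusp. It has been
conjectured to hold always (see \cite{Dal} and \cite[Ch.~8]{PPS}), and to our
knowledge the question has remained open. Taking the $\ell_i$ equal to a large
integer gives the following:

\begin{corollary}\label{arith.cor}
In every dimension at least three there is a non-elementary convex cocompact
manifold, with curvature arbitrarily close to $-1$, all of whose closed geodesics
have integer length.
\end{corollary}

On the other hand, the flow in Theorem~\ref{main.thm} is topologically mixing
if $(\ell_1+\ell_2)/(\ell_1+\ell_3)$ is irrational. A mixing hypothesis
therefore does not restore \eqref{fw.conj}.

The proof of Theorem~\ref{count.thm} shares its determinant method with \cite{BP}. There a
parametrix is built from a product region, its error is expanded in modes of
the cross-section, and the number of modes that are not negligible controls a
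Fredholm determinant. We use Fourier modes near the trapped
set, and find that the number of non-negligible ones is independent of the frequency.
The estimates in \S\ref{model.sec} rest on
the cone decomposition of Baladi--Tsujii \cite{BT}. This is suggested by the work
of Faure--Roy--Sj\"ostrand \cite{FRS}, where Ruelle resonances appear as
scattering resonances for a trapped set equal to the zero section; see also
\cite{FT} for the role of symplectic geometry in fractal bounds. The determinant
is estimated in \S\ref{count.sec}. In \S\ref{metric.sec} we construct the
metric by a conformal change that makes an approximate solution of $\abs{du}=1$
exact, and in \S\ref{trap.sec} we identify its trapped set.

\section{The model operator}\label{model.sec}

In this section and the next we assume the hypotheses of
Theorem~\ref{count.thm}. Set $h=1/k$ and
\[
P := \tfrac12\Bigl(h^2\bigl(\Delta-\tfrac{n^2}4\bigr)-1\Bigr),\qquad
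U(t):=e^{-itP/h}.
\]
The principal symbol of $P$ is $p=\frac12(\abs{\cdot}_g^2-1)$. Its Hamiltonian
flow $\varphi^t$ restricts to the geodesic flow on $S^*X$. We write
$\pi:T^*X\to X$ for the projection and use the semiclassical calculus of
\cite[App.~E]{DZ}. A \emph{cutoff operator} is a compactly microlocalized
pseudodifferential operator with compactly supported kernel.

\subsection{The linearized flow}

Since $p$ vanishes on $\Lambda$, the flow is tangent to $\Lambda$. At a periodic
point $\rho\in K$, the space $T_\rho\Lambda$ is invariant under the linearized
return map, and hence under its spectral projections onto the stable and unstable
spaces. By continuity, these projections preserve $T_\rho\Lambda$ for all
$\rho\in K$. Thus $T\Lambda|_K$ splits continuously into the flow direction, a
stable part and an unstable part.

We identify $T_\rho\Lambda$ with $T_{\pi(\rho)}X$ and let
\[
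\Psi^t: T^*_{\pi(\rho)}X\to T^*_{\pi(\varphi^t\rho)}X
\]
be the inverse transpose of $d\varphi^t|_{T_\rho\Lambda}$. The dual splitting is
$T^*_{\pi(\rho)}X=N^0_\rho\oplus N^+_\rho\oplus N^-_\rho$. Here
$N^+\oplus N^-$ is the annihilator of the flow direction, and $\Psi^t$ expands
$N^+$ and contracts $N^-$ at uniform exponential rates. In terms of the
components of a covector $\xi$, define
\[
q_\rho(\xi):=\abs{\xi^+}-\abs{\xi^-}.
\]

\begin{lemma}\label{cone.lemma}
There exists $T\ge1$ with the following property. If $\rho\in K$, $t\ge T$ and
$0\ne\xi\in N^+_\rho\oplus N^-_\rho$, then $\rho'=\varphi^t\rho$ and
$\xi'=\Psi^t\xi$ satisfy one of the conditions
\begin{equation}\label{abc}
\begin{aligned}
&\text{\rm(a)}\quad q_{\rho'}(\xi')>0 \text{ and } \abs{\xi'}>2\abs{\xi},\\
&\text{\rm(b)}\quad q_\rho(\xi)<0 \text{ and } \abs{\xi'}<\tfrac12\abs{\xi},\\
&\text{\rm(c)}\quad q_\rho(\xi)<0<q_{\rho'}(\xi').
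\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
If $q_\rho(\xi)\ge0$, then $\abs{\xi^+}\ge\frac12\abs\xi$, and (a) holds for
large $T$. In the same way, $q_{\rho'}(\xi')\le0$ implies (b). The remaining
case is (c).
\end{proof}

\subsection{Mode decomposition}

For $\rho\in K$, let $y$ denote normal coordinates centered at $\pi(\rho)$, and
write $\Lambda$ near $\rho$ as the graph of $du_\rho$. For a small $\kappa>0$,
to be fixed in Proposition~\ref{mode.prop}, set
\[
\calU_\rho:=\bigl\{(y,du_\rho(y)+\eta):\>\abs y<\kappa,\ \abs\eta<\kappa\bigr\}.
\]
We use $(y,\eta)$ as coordinates on this set. Choose finitely many points
$\rho_\alpha$ such that the sets $\calU_\alpha:=\calU_{\rho_\alpha}$ cover $K$,
and abbreviate $u_\alpha$, $q_\alpha$ accordingly. Let $K_-\subset S^*X$ be the
closed set of points whose forward orbit is bounded.

\begin{lemma}\label{cutoff.lemma}
There are functions $b_\alpha\in\cinf_0(\calU_\alpha)$ and cutoff operators
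$A_\alpha$, supported in the coordinate balls, with the following properties.
We have $b_\alpha=1$ near $\WF(A_\alpha)$, the sum $A:=\sum A_\alpha$ equals $1$
microlocally near $K$, and the compact set
\[
Z:=\WF(1-A)\cap\bigcup_\alpha\ \bigcup_{T\le t\le T+1}\varphi^t(\supp b_\alpha)
\]
is disjoint from $K_-$.
\end{lemma}
\begin{proof}
The level sets of $x$ are strictly convex for small $x$. Hence there is a compact
region $X_c\subset X$, containing $\pi(K)$, such that an orbit in $K_-$ starting
over $X_c$ lies over its interior at all positive times. The compact sets
$K_a:=\varphi^a(K_-\cap\pi^{-1}X_c)$ decrease to $K$ as $a\to\infty$, and
$K_{a+1}$ lies in the interior of $K_a$ relative to $K_-$.

Fix $a$ with $K_a\subset\bigcup\calU_\alpha$. A microlocal partition of unity
gives $A_\alpha$ and $b_\alpha$ such that $A=1$ microlocally near $K_{a+1}$ and
$K_-\cap\supp b_\alpha\subset K_a$. If $\rho\in\supp b_\alpha$ and
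$\varphi^t\rho\in K_-$ with $t\ge1$, then $\rho\in K_a$. Therefore
$\varphi^t\rho\in K_{a+1}$, which does not meet $\WF(1-A)$.
\end{proof}

We regard each coordinate ball as a subset of the torus
$(\bbR/2\pi\bbZ)^{n+1}$. A \emph{mode} is a pair $(\alpha,\xi)$ with
$\xi\in\bbZ^{n+1}\subset T^*_{\pi(\rho_\alpha)}X$, and $\ell^2$ denotes the
square-summable sequences indexed by modes. Define $\calF:L^2(X)\to\ell^2$ and
$J:\ell^2\to L^2(X)$ by
\[
\begin{split}
(\calF f)_{\alpha\xi}&:=(2\pi)^{-n-1}\int e^{-i\xi\cdot y}e^{-iu_\alpha(y)/h}
A_\alpha f(y)\,dy,\\
Jv&:=\sum_{\alpha,\xi}v_{\alpha\xi}\,b_\alpha(y,h\xi)\,
e^{i\xi\cdot y}e^{iu_\alpha(y)/h}.
\end{split}
\]
Apart from the factors $e^{iu_\alpha/h}$, the operator $J$ is given by the
quantizations of the symbols $b_\alpha$ on the torus. Thus $J$ and $\calF$ are
bounded uniformly in $h$, the range of $J$ is microlocalized in
$\bigcup\supp b_\alpha$, and
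\begin{equation}\label{JF}
J\calF=A+O(h^\infty).
\end{equation}
Fix $\phi\in\cinf_0(T,T+1)$ with $\int\phi=1$. The model operator is the entire
family
\[
M(z):=\int\phi(t)e^{itz}\,\calF U(t)J\,dt
\]
on $\ell^2$. It plays the part of the monodromy operator of \cite{NSZ}. With
$\omega(z):=\max_{t\in[T,T+1]}\abs{e^{itz}}$, the unitarity of $U(t)$ gives
\begin{equation}\label{M.l2}
\norm{M(z)}_{\ell^2\to\ell^2}\le C\omega(z).
\end{equation}

\subsection{Model operator estimates}

We assign to each mode a weight, with $w_\alpha(0):=1$ and otherwise
\[
w_\alpha(\xi):=\begin{cases}\abs\xi^{-1}&q_\alpha(\xi)\ge0,\\
\abs\xi&q_\alpha(\xi)<0.\end{cases}
\]
Up to a rapidly decreasing error, $M(z)$ lowers this weight.

\begin{prop}\label{mode.prop}
For $\kappa$ sufficiently small, the matrix entries of $M(z)$ with
$w_{\alpha'}(\xi')>\frac12w_\alpha(\xi)$ satisfy
\[
\abs{M_{\alpha'\xi',\alpha\xi}(z)}\le
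C_N\brak z^N\omega(z)\,(1+\abs\xi+\abs{\xi'})^{-N}
\]
for every $N$, uniformly in $h$.
\end{prop}
\begin{proof}
The entry vanishes unless $\eta:=h\xi$ satisfies $\abs\eta<\kappa$. Consider the
Hamilton--Jacobi problem
\[
\del_t\psi+p(y',\del_{y'}\psi)=0,\qquad \psi(0,y,\eta)=u_\alpha(y)+\eta\cdot y.
\]
Since $\Lambda$ is locally invariant and locally a graph, there is a smooth
solution $\psi(t,y',\eta)$ for $0\le t\le T+1$, for $y'$ near
$\pi(\varphi^t\rho_\alpha)$, and for small $\eta$. By compactness of $K$, the
size of these neighborhoods and the bounds on derivatives of $\psi$ are
independent of $\rho_\alpha$ and $\kappa$. At $\eta=0$ we have
\begin{equation}\label{psi.zero}
\del_t\psi=0,\qquad (y',\del_{y'}\psi)\in\Lambda,\qquad\del_\eta\psi=Y(t,y'),
\end{equation}
where $Y(t,y')$ is the initial position of the orbit in $\Lambda$ that reaches
$y'$ at time $t$.

The WKB construction, with Duhamel's formula to control the remainder, gives
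\[
A_{\alpha'}U(t)\bigl[b_\alpha(y,\eta)e^{i(u_\alpha+\eta\cdot y)/h}\bigr]
=a(t,y',\eta;h)\,e^{i\psi(t,y',\eta)/h}+O_{\cinf_0}(h^\infty).
\]
The amplitude is bounded with all derivatives, and it vanishes unless
$\varphi^t\rho_\alpha$ is within $O(\kappa)$ of $\rho_{\alpha'}$. The remainder
contributes $O(h^\infty\brak{\xi'}^{-\infty})\,\omega(z)$ to the matrix entry,
which is acceptable because $\abs\xi<\kappa/h$. The main term is a constant
multiple of
\begin{equation}\label{osc.int}
\iint\phi(t)e^{itz}a\,e^{i\Phi}\,dt\,dy',\qquad
\Phi:=\frac{\psi(t,y',h\xi)-u_{\alpha'}(y')}h-\xi'\cdot y'.
\end{equation}
Because $\Lambda$ is embedded, \eqref{psi.zero} shows that
$\psi(t,y',0)-u_{\alpha'}(y')$ is locally constant near the support of $a$.
Taylor expansion in $\eta$ then gives
\begin{equation}\label{dPhi}
d_{t,y'}\Phi=d_{t,y'}\bigl(\xi\cdot Y(t,y')-\xi'\cdot y'\bigr)+O(\kappa\abs\xi),
\end{equation}
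with a constant independent of $\kappa$. The higher derivatives of $\Phi$ are
$O(\abs\xi)$, uniformly in $h$.

We claim that the following holds for small $\kappa$. If
$\abs{d\Phi}<\kappa(\abs\xi+\abs{\xi'})$ at some point of the support of the
integrand, then $\abs\xi\asymp\abs{\xi'}$ and one of the conditions \eqref{abc}
holds with $\rho=\rho_\alpha$ and $\rho'=\rho_{\alpha'}$. Otherwise, take a
sequence of counterexamples with $\kappa\to0$ and divide $(\xi,\xi')$ by
$\abs\xi+\abs{\xi'}$. Along a subsequence, the time $t$, the coordinate frames
and the normalized covectors converge, while $\rho_\alpha\to\rho\in K$ and
$\rho_{\alpha'}\to\varphi^t\rho$. The $t$ component of \eqref{dPhi} shows that
the limit of $\xi$ annihilates the flow direction. The $y'$ component shows that
$\xi'=\Psi^t\xi$ in the limit. Both limits are therefore nonzero, and by
Lemma~\ref{cone.lemma} they satisfy one of the conditions \eqref{abc}. These
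conditions are open, so the claim follows.

When $\abs\xi,\abs{\xi'}\ge2$, each of the conditions \eqref{abc} implies
$w_{\alpha'}(\xi')\le\frac12w_\alpha(\xi)$. For the entries under consideration
we thus have $\abs{d\Phi}\ge\kappa(\abs\xi+\abs{\xi'})$ once
$\abs\xi+\abs{\xi'}$ is large, and repeated integration by parts in
\eqref{osc.int} gives the estimate. For bounded $\xi,\xi'$ it follows from
\eqref{M.l2}.
\end{proof}

Let $j_\alpha(\xi):=\lfloor\log_2w_\alpha(\xi)\rfloor$. For an integer $m\ge1$
we define the sequence space $\calH$ by
\[
\norm v_\calH^2:=\sum_{\alpha,\xi}2^{2mj_\alpha(\xi)}\abs{v_{\alpha\xi}}^2.
\]
Since $J$ involves only modes with $\abs\xi<\kappa/h$, and the $A_\alpha$ are
compactly microlocalized,
\begin{equation}\label{temper}
\norm J_{\calH\to L^2}+\norm\calF_{L^2\to\calH}=O(h^{-m}).
\end{equation}

\begin{prop}\label{M.prop}
Given $\beta>0$, there exist $m$, a finite-rank orthogonal projection $\Pi$ on
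$\calH$, and a point $z_0\in i[1,\infty)$, all independent of $h$, such that
\[
\norm{M(z)}_{\calH\to\calH}\le C,\qquad
\norm{M(z)(1-\Pi)}_{\calH\to\calH}\le\tfrac14
\]
for $\abs{\re z}\le3$ and $\im z\ge-\beta-2$, and such that
$\norm{M(z_0)}_{\calH\to\calH}\le\frac14$.
\end{prop}
\begin{proof}
Let $\Pi_j$ be the projection onto the modes with $j_\alpha(\xi)=j$, and split
$M=M'+M''$, where
\[
M':=\sum_{d\ge1}\ \sum_{j\in\bbZ}\Pi_{j-d}M\Pi_j.
\]
By orthogonality, the inner sum has norm at most
$2^{-md}\norm M_{\ell^2\to\ell^2}$ on $\calH$. Hence
$\norm{M'}_{\calH\to\calH}\le C2^{-m}\omega(z)$ by \eqref{M.l2}, with $C$
independent of $m$. We fix $m$ so that this is at most $\frac18$ on the
half-strip.

The entries of $M''$ have $j_{\alpha'}(\xi')\ge j_\alpha(\xi)$, so
Proposition~\ref{mode.prop} applies to them. Let $\Pi$ be the projection onto the
modes with $\abs\xi\le R$. The weights grow at most polynomially, so
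Hilbert--Schmidt estimates give, for some $N$,
\[
\norm{M''}_{\calH\to\calH}+R\norm{M''(1-\Pi)}_{\calH\to\calH}
\le C\brak z^N\omega(z).
\]
The right side is bounded on the half-strip and tends to $0$ as
$\im z\to\infty$. It remains to take $R$ and $\im z_0$ large.
\end{proof}

\section{Resonance counting in strips}\label{count.sec}

We relate $z$ to the spectral parameter by $s=\nh-ih^{-1}\sqrt{1+2hz}$, so that
\[
P-hz=\tfrac{h^2}2\bigl(\Delta-s(n-s)\bigr),\qquad s=\nh-i(k+z)+O(h)
\]
for bounded $z$. The resonance set is symmetric under conjugation. To prove
Theorem~\ref{count.thm}, it therefore suffices to bound the number of poles of
the continuation of $(P-hz)^{-1}$ in
\[
Q_0:=\{\abs{\re z}\le2,\ -\beta-1\le\im z\le1\}.
\]
We will work in the larger rectangle
\[
Q:=\{\abs{\re z}<3,\ -\beta-2<\im z<\im z_0+1\}.
\]

The ends are handled by Vasy's non-trapping estimate \cite{Vasy1,Vasy2}. For the
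version with an absorbing term, stated next, see \cite[\S\S4.1, 4.4]{Dy15}.

\begin{prop}\label{vasy.prop}
Let $W\ge0$ be a cutoff operator that is elliptic on $K$. For small $h$, the
operator $R_W(z):=(P-hz-iW)^{-1}$ continues holomorphically from $\im z>0$ to
$Q$, as a map $L^2_{\rm comp}\to L^2_{\rm loc}$. There exists $N$ such that
$\norm{\chi R_W(z)\chi}=O(h^{-N})$ for every $\chi\in\cinf_0(X)$. Moreover, if
$B_1,B_2$ are cutoff operators and $\WF(B_1)$ is disjoint from
\[
\WF(B_2)\cup\bigcup_{t\ge0}\varphi^t\bigl(\WF(B_2)\cap S^*X\bigr),
\]
then $B_1R_W(z)B_2=O(h^\infty)$.
\end{prop}

\subsection{The parametrix}

By Lemma~\ref{cutoff.lemma} there is a cutoff operator $B$, equal to $1$
microlocally near $Z$, with $\WF(B)\cap K_-=\emptyset$. The compact set
$\WF(B)\cap S^*X$ escapes uniformly to infinity under the forward flow. The
union of its forward orbits is thus closed and disjoint from $K$. We may
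therefore choose $W$ in Proposition~\ref{vasy.prop} with $\WF(W)$ so close to
$K$ that
\begin{equation}\label{W.choice}
WR_W(z)B=O(h^\infty),\qquad (1-A)W=O(h^\infty).
\end{equation}

Let $\chi\in\cinf_0(X)$ equal $1$ near the closed coordinate balls and near
$\pi(\varphi^t\supp b_\alpha)$, for all $\alpha$ and $0\le t\le T+1$. With
$\tilde\phi(t):=\int_t^\infty\phi$, define
\[
E_0(z):=\frac ih\int_0^\infty\tilde\phi(t)e^{itz}\chi U(t)J\,dt,\qquad
V(z):=\int\phi(t)e^{itz}\chi U(t)J\,dt.
\]
Note that $\calF V=M$. Egorov's theorem gives $[P,\chi]U(t)J=O(h^\infty)$ for
$0\le t\le T+1$, and also $(1-B)(1-A)V=O(h^\infty)$. Integration by parts in
$t$ then yields
\[
(P-hz)E_0=J-V+O(h^\infty).
\]
We remove the part of $V$ that escapes by setting $E_1:=E_0+R_W(1-A)V$. Since
$(P-hz)R_W=1+iWR_W$, it follows from \eqref{JF} and \eqref{W.choice} that
\begin{equation}\label{param}
\begin{split}
(P-hz)E_1&=J(1-M)+O(h^\infty),\\
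(P-hz)R_W&=1+iJ\calF WR_W+O(h^\infty).
\end{split}
\end{equation}

Fix a compact region $X_1$ containing the supports of $\chi$ and of the kernel of
$W$, and let the second line of \eqref{param} act on $L^2(X_1)$. Both remainders
are holomorphic in $z\in Q$ and take values in $L^2(X_1)$. The first involves
only modes with $\abs\xi<\kappa/h$, so it is also $O(h^\infty)$ as an operator on
$\calH$. On $L^2(X_1)\oplus\calH$ we define
\[
E(z)(f,v):=R_W(z)f+E_1(z)v,\qquad\tilde J(f,v):=f+Jv.
\]
Then \eqref{param} takes the exact form
\begin{equation}\label{param2}
(P-hz)E(z)=\tilde J\,\calT(z),\qquad
\calT(z)=\begin{pmatrix}1+O(h^\infty)&O(h^\infty)\\
i\calF WR_W(z)&1-M(z)\end{pmatrix},
\end{equation}
where the two remainders have been placed in the first row.

\subsection{Estimate of the determinant}

\begin{proof}[Proof of Theorem~\ref{count.thm}]
By \eqref{temper} and Proposition~\ref{vasy.prop}, the lower left entry of
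$\calT$ has norm $O(h^{-N_1})$ for some $N_1$. We give $L^2(X_1)\oplus\calH$ the
Hilbert norm whose square is $\norm f^2+h^{2N_1+2}\norm v^2_\calH$. Both
off-diagonal entries then have norm $O(h)$. By Proposition~\ref{M.prop}, for
small $h$ and $z\in Q$,
\[
\calT(z)=\calT_0(z)-\calT_1(z),\qquad \calT_1(z):=0\oplus M(z)\Pi,\qquad
\norm{\calT_0(z)-1}\le\tfrac12.
\]
The Fredholm determinant
\[
D(z):=\det\bigl(1-\calT_0(z)^{-1}\calT_1(z)\bigr)
\]
is holomorphic in $Q$. If $r$ is the rank of $\Pi$, then
\[
\sup_Q\abs D\le(1+2C)^r,\qquad\abs{D(z_0)}\ge2^{-r}.
\]
We map $Q$ conformally onto the unit disk, sending $z_0$ to $0$, and apply
Jensen's formula. This bounds the number of zeros of $D$ in $Q_0$ independently
of $h$.

It remains to compare multiplicities. For $f\in L^2(X_1)$, \eqref{param2} gives
\[
(P-hz)^{-1}f=E(z)\calT(z)^{-1}(f,0).
\]
This holds first for $\im z>0$, and then on $Q$ by meromorphic continuation.
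Suppose that $D$ vanishes to order $\mu$ at $z_1$. By the Gohberg--Sigal
factorization \cite{GS}, near $z_1$ the operator $\calT(z)^{-1}$ is a holomorphic
family plus a sum of terms $(z-z_1)^{-\mu_i}a_i(z)\otimes a_i'(z)$, with
$a_i,a_i'$ holomorphic and $\sum\mu_i=\mu$. Such a term has a residue of rank at
most $\mu_i$, even after multiplication by holomorphic factors or a change of
variable. At the corresponding point $\zeta$, the residue of $R_g(s)$ therefore
has rank at most $\mu$ on $L^2(X_1)$.

The restriction to $L^2(X_1)$ does not lower the rank. Indeed, the residue has a
symmetric kernel, and its range consists of solutions of
$(\Delta-\zeta(n-\zeta))^jf=0$ for some $j$. By unique continuation and
induction on $j$, no nonzero solution vanishes on an open set.
\end{proof}

\section{Construction of the metric}\label{metric.sec}

We now turn to Theorem~\ref{main.thm}, taking $n=2$ until \S\ref{final.sec}. The
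hyperbolic metric is denoted by $g_0$.

\subsection{Eikonals near a geodesic}

Fix a totally geodesic plane $\bbH^2\subset\bbH^3$. To a unit-speed geodesic in
$\bbH^2$ we attach coordinates $(t,y)\in\bbR\times\bbR^2$, by writing the points
of the hyperboloid model as
\[
\bigl(\sqrt{1+\abs y^2}\cosh t,\ \sqrt{1+\abs y^2}\sinh t,\ y_1,\ y_2\bigr).
\]
The geodesic is $\{y=0\}$ and the plane is $\{y_2=0\}$. We may take the function
$y_2$ to be the same for all such geodesics. In these coordinates,
\begin{equation}\label{dual.metric}
\abs{du}_{g_0}^2=\frac{(\del_tu)^2}{1+\abs y^2}+\abs{\del_yu}^2
+(y\cdot\del_yu)^2.
\end{equation}
In particular, if $u=t+\frac12\brak{G(t)y,y}+O(\abs y^3)$ with $G$ symmetric,
then $G$ is the Hessian of $u$ in the directions normal to the geodesic, and
\begin{equation}\label{riccati}
\abs{du}_{g_0}^2-1=\brak{(G'+G^2-1)y,y}+O(\abs y^3).
\end{equation}

We will make particular use of the saddle-shaped function
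\[
v:=t-\tfrac12\log(1+y_1^2)+\tfrac12\log(1+y_2^2).
\]
By \eqref{dual.metric}, the error $e(y):=\abs{dv}_{g_0}^2-1$ is a smooth
symmetric function of $(y_1^2,y_2^2)$ that vanishes when $y_1y_2=0$. Thus
$e(y)$ is a smooth multiple of $y_1^2y_2^2$. For every $L$, the half-turn
\begin{equation}\label{halfturn}
(t,y_1,y_2)\mapsto(2L-t,y_2,y_1)
\end{equation}
is an isometry of $g_0$ that preserves $e$ and changes the sign of $v-L$.

\subsection{The ideal triangle}

Take an ideal triangle in $\bbH^2$, with center $o$ and vertices $p_1,p_2,p_3$.
Let $a_i$ be the ray from $o$ to $p_i$. We write $(t,y)$ for the coordinates
attached to $a_i$, with $t=0$ at $o$, and $v_i$ for the corresponding function
$v$. Along a side $\sigma$, oriented from $p_i$ to $p_j$, we denote the
coordinates by $(\tau,\ty)$, with $\tau=0$ at the point nearest to $o$.

Up to sign and an additive constant, the Busemann function of $p_j$ is
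\[
B_j=t-\tfrac12\log(1+\abs y^2)=\tau+c-\tfrac12\log(1+\abs\ty^2).
\]
By symmetry, the constant $c$ is the same at all six ends of the sides. We have
\[
v_j=B_j+\tfrac12\log(1+y_2^2)+\tfrac12\log\Bigl(1+\frac{y_2^2}{1+y_1^2}\Bigr).
\]
Using this at both ends of $\sigma$, we obtain
\begin{equation}\label{ends}
\begin{split}
v_j-c&=\tau+\tfrac12\bigl(-\ty_1^2+\lambda(\tau)\ty_2^2\bigr)+O(\abs\ty^3),\\
c-v_i&=\tau+\tfrac12\bigl(\ty_1^2-\lambda(-\tau)\ty_2^2\bigr)+O(\abs\ty^3),
\end{split}
\end{equation}
where $\lambda$ is the value of $(1+y_1^2)^{-1}$ along $\sigma$. As
$\tau\to\infty$, both $\lambda-1$ and $\lambda'$ decay exponentially.

The two saddles in \eqref{ends} differ by a quarter turn. Since the sides are
disjoint, this turn can be made arbitrarily slowly along each side separately,
and by \eqref{riccati} the resulting error is small. Perturbations of this kind,
supported in a thin tube around a geodesic segment, go back to
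Klingenberg--Takens \cite{KT}.

Fix a radial function $\chi_0\in\cinf_0(\{\abs y<2\})$ equal to $1$ for
$\abs y\le1$. Given $\delta,\delta',S>0$, we define the \emph{tube pieces} and
\emph{side pieces}
\[
\Omega_i:=\{\abs y<\delta,\ v_i-c>S+2\},\qquad
\Omega_\sigma:=\{\abs\ty<\delta',\ \abs\tau<S+3\}.
\]

\begin{prop}\label{triangle.prop}
For every $\vep_1>0$ there are constants $\delta,S,\delta'$, smooth functions
$u_\sigma$ defined near $\overline\Omega_\sigma$, and $f\in\cinf(\bbH^3)$ with
$\norm f_{C^2}\le\vep_1$, such that the metric $g_\infty:=(1+f)g_0$ has the
following properties.
\begin{enumerate}
\item Outside a compact set, $f$ equals $\chi_0(y/\delta)e(y)$ within
$\{\abs y<2\delta\}$ along each ray $a_i$, and vanishes elsewhere.
\item We have $\abs{dv_i}_{g_\infty}=1$ on $\Omega_i$ and
$\abs{du_\sigma}_{g_\infty}=1$ on $\Omega_\sigma$.
\item The tube pieces have disjoint closures, and so do the side pieces. If
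$\sigma$ runs from $p_i$ to $p_j$, then $\overline\Omega_\sigma$ meets
$\Omega_j$ exactly in the set $\{u_\sigma>S+2\}$, near whose closure
$u_\sigma=v_j-c$. It meets $\Omega_i$ exactly in $\{u_\sigma<-S-2\}$, near whose
closure $u_\sigma=c-v_i$. It does not meet the third tube piece.
\item Each side is a geodesic of $g_\infty$, lies in the union of the pieces,
and is a gradient line of the functions $u_\sigma$, $v_i$, $v_j$. Along it, their
Hessians $H$ satisfy $\abs{H\eta}^2\ge\frac9{10}\abs\eta^2$ for $\eta$ normal to
the side.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\theta$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on
$[1,\infty)$. Define $f_1$ to be the sum, over the three rays, of the functions
$\theta(t-1)\chi_0(y/\delta)e(y)$. For small $\delta$ the three terms have
disjoint supports, and $\norm{f_1}_{C^2}=O(\delta^2)$. Both $f_1$ and $df_1$
vanish on $\bbH^2$.

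Next take $S$ so large that, for $\abs\tau\ge S$, each side lies in the region
$\{t>2,\ \abs y<\delta/2\}$ of the corresponding ray. We also require that
$t>2$ on the tube pieces. Put
\[
G_0(\tau):=\begin{pmatrix}\cos\vartheta&\sin\vartheta\\
\sin\vartheta&-\cos\vartheta\end{pmatrix},\qquad
\vartheta:=\pi\,\theta\Bigl(\frac{\tau+S}{2S}\Bigr).
\]
Then $G_0^2=1$ and $G_0'=O(1/S)$. With $\theta_\pm:=\theta(\pm\tau-S)$, define
\[
u_\sigma:=(1-\theta_+-\theta_-)\bigl(\tau+\tfrac12\brak{G_0\ty,\ty}\bigr)
+\theta_+(v_j-c)+\theta_-(c-v_i).
\]
By \eqref{ends}, $u_\sigma=\tau+\frac12\brak{G\ty,\ty}+O(\abs\ty^3)$, where
$G-G_0$ and its derivative are exponentially small in $S$. Consider
\[
e_\sigma:=\abs{du_\sigma}_{g_0}^2-1-f_1.
\]
By \eqref{riccati}, $e_\sigma$ and $de_\sigma$ vanish on $\sigma$, and the second
derivatives of $e_\sigma$ on $\sigma$ are $O(S^{-1}+\delta^2)$. For small
$\delta'$, the function $e_\sigma$ vanishes identically on
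$\{S+1\le\abs\tau\le S+3,\ \abs\ty\le2\delta'\}$. We can therefore define
\[
f_2:=\sum_\sigma\chi_0(\ty/\delta')\,e_\sigma,
\]
with each term extended by zero to $\abs\tau>S+1$. Taylor's formula gives
\[
\norm{f_2}_{C^2}\le C(S^{-1}+\delta^2)+C_{S,\delta}\,\delta',
\]
with $C$ an absolute constant. Set $f:=f_1+f_2$. Choosing $\delta$, then $S$,
then $\delta'$, we obtain $\norm f_{C^2}\le\vep_1$. Property (1) is clear.

Along $\sigma$ we have $u_\sigma=v_j-c=c-v_i=\tau$, while the third function
$v_l$ is bounded above there independently of $S$. For large $S$ and small
$\delta'$, compactness now gives (3). It also shows that $f_2$ vanishes on the
tube pieces, and that each term of $f_2$ vanishes near the other two sides and
on their side pieces. Hence $1+f=\abs{dv_i}^2_{g_0}$ on $\Omega_i$ and
$1+f=\abs{du_\sigma}^2_{g_0}$ on $\Omega_\sigma$, which is (2).

Finally, $f$ and $df$ vanish on the sides. The metrics $g_\infty$ and $g_0$ thus
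have the same connection there, and (4) follows from \eqref{ends} and the
estimate on $G-G_0$.
\end{proof}

We fix these data, with $\vep_1$ so small that every conformal change of $g_0$ by
a factor within $\vep_1$ of $1$ in $C^2$ has curvature in $[-1-\vep,-1+\vep]$.

\subsection{Gluing}

Let $L_i:=c+\ell_i/2$, and let $\iota_i$ be the half-turn \eqref{halfturn} in the
coordinates of $a_i$, with $L=L_i$. It exchanges the two sides of the totally
geodesic plane $\{t=L_i\}$. For large $\ell_i$, the three half-spaces
$\{t>L_i\}$ have disjoint closures in $\bbH^3\cup\del\bbH^3$. By the ping-pong
lemma, the $\iota_i$ then generate a convex cocompact group
$\Gamma^*\simeq\bbZ_2*\bbZ_2*\bbZ_2$, with the complement of these half-spaces as
a fundamental domain. The words of even length form a Schottky group $\Gamma$ of
rank two. We set $X:=\Gamma\backslash\bbH^3$.

Near the plane $\{t=L_i\}$ we have $f=\chi_0(y/\delta)e(y)$, which is invariant
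under $\iota_i$. The restriction of $f$ to the fundamental domain is compactly
supported, and it extends to a smooth $\Gamma^*$-invariant function. We keep the
name $f$ for the extension and define
\[
g:=(1+f)g_0.
\]
This descends to a metric on $X$, hyperbolic outside a compact set, with
curvature in $[-1-\vep,-1+\vep]$.

The manifold $X$ consists of two copies of the fundamental domain. It contains
six side pieces and three tube pieces, where the latter now have the form
\[
\bigl\{\abs y<\delta,\ \abs{v_i-L_i}<\ell_i/2-S-2\bigr\}.
\]
Let $\Omega\subset X$ be the union of these nine sets. We write $u$ for any of
the functions $\pm u_\sigma$, $\pm v_i$. On overlaps they agree up to sign and
additive constants. Therefore
\begin{equation}\label{Lambda.def}
\Lambda:=\{\pm du(q):\>q\in\Omega\}\subset S^*X
\end{equation}
is an embedded Lagrangian submanifold, locally the graph of a differential. The
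second and third covariant derivatives of $u$ are bounded on $\Omega$
independently of the $\ell_i$.

\section{The trapped set}\label{trap.sec}

The images under $\Gamma^*$ of the segments $a_i([0,L_i])$ form a trivalent tree
in $\bbH^3$. Its edges are geodesic segments of $g_0$, of lengths $2L_i$, meeting
at angles $2\pi/3$. By a \emph{path} we mean a bi-infinite edge path without
backtracking. For large $\ell_i$, the paths are quasi-geodesics for $g_0$, and so
for $g$, with uniform constants. The Morse lemma gives a constant $R_0$,
independent of the $\ell_i$, such that each path is within Hausdorff distance
$R_0$ of a unique geodesic of $g$. The limit set of $\Gamma$ is the set of ends
of the tree, so these geodesics are exactly the lifts of the trapped geodesics.

\subsection{The product structure}

We identify vectors and covectors by means of $g$, and write $H:=\nabla^2u$.

\begin{lemma}\label{close.lemma}
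Let $\eta_0>0$. If the $\ell_i$ are sufficiently large, then every $\rho\in K$
lies over $\Omega$. For a suitable sign of $u$ we have
$\abs{\rho-\nabla u}<\eta_0$, and $\abs{H\eta}^2\ge\frac34\abs\eta^2$ for all
$\eta\perp\nabla u$ at the point $\pi(\rho)$.
\end{lemma}
\begin{proof}
Suppose not, and take a sequence of counterexamples with $\min\ell_i\to\infty$.
Lift $\rho$ to $\bbH^3$ and choose a point of the associated path within $R_0$
of $\pi(\rho)$. After applying an element of $\Gamma^*$ and passing to a
subsequence, we may assume that this point is $a_i(t)$, with $i$ fixed and
$0\le t\le L_i$.

If $t$ stays bounded, then we may assume that the path follows $a_i\cup a_j$ for
a fixed $j$, and that $\rho$ converges. On each compact set the metric is
eventually equal to $g_\infty$. The limit of $\rho$ is therefore tangent to a
complete geodesic of $g_\infty$ lying within $R_0$ of $a_i\cup a_j$. This
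geodesic stays a bounded distance from the side joining $p_i$ to $p_j$. Since the
curvature is pinched negative, it coincides with that side. By
Proposition~\ref{triangle.prop}(4), the conclusions of the lemma hold far along
the sequence, which is a contradiction.

If $t\to\infty$ along a subsequence, we translate along $a_i$ to bring $a_i(t)$
back to $o$. On each compact set the metric is then eventually equal to
$(1+\chi_0(y/\delta)e(y))g_0$, for which the axis $\{y=0\}$ is a geodesic. The
same argument shows that $\rho$ converges to a vector tangent to the axis. The
axis is a gradient line of $v_i$, with normal Hessian
$\operatorname{diag}(-1,1)$, so we again have a contradiction.
\end{proof}

\begin{prop}\label{product.prop}
If the $\ell_i$ are sufficiently large, then $K\subset\Lambda$.
\end{prop}
\begin{proof}
Let $\gamma$ be a trapped unit-speed geodesic. We apply Lemma~\ref{close.lemma},
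with a small $\eta_0$ independent of the $\ell_i$. It determines the sign of $u$
continuously along $\gamma$, in such a way that $\eta:=\dot\gamma-\nabla u$
satisfies $\abs\eta<\eta_0$. Since $\abs{\nabla u}=1$, we have $H\nabla u=0$, and
hence
\[
\nabla_{\dot\gamma}\eta=-H\eta,\qquad\brak{\eta,\nabla u}=-\tfrac12\abs\eta^2.
\]
We also have the Riccati equation
\[
\nabla_{\nabla u}H+H^2+\operatorname{Rm}(\cdot,\nabla u)\nabla u=0.
\]
It follows that the function $\mathcal Q:=\brak{H\eta,\eta}$ satisfies
\[
\begin{split}
\dot{\mathcal Q}&=-\brak{\operatorname{Rm}(\eta,\nabla u)\nabla u,\eta}
-3\abs{H\eta}^2+\brak{(\nabla_\eta H)\eta,\eta}\\
&\le\bigl(\tfrac{11}{10}-\tfrac94+C\eta_0\bigr)\abs\eta^2,
\end{split}
\]
with $C$ independent of the $\ell_i$. For small $\eta_0$ we obtain
$\dot{\mathcal Q}\le-\abs\eta^2\le-\abs{\mathcal Q}/C'$. If $\mathcal Q$ were
nonzero at some time, it would grow exponentially in one time direction. But
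$\mathcal Q$ is bounded. Thus $\mathcal Q\equiv0$, and so $\eta\equiv0$.
\end{proof}

\subsection{Lengths and dimension}

Let $K_0\subset K$ be the part lying over the central sections $\{v_i=L_i\}$ of
the three tubes. It is a disjoint union of six compact sets, labeled by the
oriented edges of $\Theta=\Theta(\ell_1,\ell_2,\ell_3)$.

\begin{prop}\label{graph.prop}
For sufficiently large $\ell_i$, the flow on $K$ is conjugate to the geodesic
flow of $\Theta$. If $\ell:=\max\ell_i$, then
\[
\dim_HK\ge1+\frac{2\log2}{(1+\vep)\ell}.
\]
\end{prop}
\begin{proof}
By Proposition~\ref{product.prop}, a trapped geodesic is a complete gradient line
in $\Omega$, along which $u$ increases at unit speed. In particular it leaves
each piece in finite time. By Proposition~\ref{triangle.prop}(3), it can leave a
tube piece only at a point of a side piece where $\abs{u_\sigma}=S+2$. It then
remains in that side piece until $u_\sigma$ reaches the opposite value, and there
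it enters a different tube piece.

The relations $u_\sigma=c-v_i$ and $u_\sigma=v_j-c$ show that the time between
crossings of the two central sections is exactly
\[
(L_i-c)+(L_j-c)=\tfrac12(\ell_i+\ell_j).
\]
This is also the distance between the midpoints of the corresponding edges of
$\Theta$.

The successive labels of an orbit in $K_0$ thus form a path in $\Theta$. A lift
of the geodesic stays a bounded distance from the corresponding path in the tree.
Since each path in the tree is shadowed by exactly one geodesic, this coding is a
bijection from $K_0$ onto the set of paths with a marked edge. It is continuous
and $K_0$ is compact, so it is a homeomorphism. It preserves return times, which
proves the first claim.

The Jacobi equation gives $\norm{d\varphi^t}\le e^{(1+\vep)\abs t}$ in the Sasaki
metric. Hence there is a $c_0>0$ such that two points of $K_0$ at distance less
than $c_0e^{-(1+\vep)N\ell}$ have the same labels for $N$ steps in each time
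direction. Each oriented edge has two successors, so the uniform Markov measure
gives mass $\frac16 4^{-N}$ to every such cylinder. By the mass distribution
principle,
\[
\dim_HK_0\ge\frac{\log4}{(1+\vep)\ell}.
\]
A smooth flow box identifies a part of $K$ with the product of $K_0$ and an
interval, and the dimension bound follows.
\end{proof}

\subsection{Completing the proof}\label{final.sec}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
For $n=2$, parts (1) and (2) are Proposition~\ref{graph.prop}. The trapped set is
hyperbolic because the curvature is negative, and closed orbits are dense in it
by (1). It is of product type by \eqref{Lambda.def} and
Proposition~\ref{product.prop}. Part (3) thus follows from
Theorem~\ref{count.thm}.

For $n\ge3$, write $\bbH^{n+1}$ as the warped product $\bbH^3\times\bbH^{n-2}$,
with metric $\cosh^2r\,g_0+g_{\bbH^{n-2}}$. Here $r$ is the distance from a base
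point of $\bbH^{n-2}$, and $\bbH^1=\bbR$. Let $\Gamma$ act on the first factor,
and equip the quotient with
\[
g:=\cosh^2r\,\bigl(1+\chi_1(r)f\bigr)g_0+g_{\bbH^{n-2}},
\]
where $\chi_1$ is a fixed compactly supported function equal to $1$ near $0$.
This metric is hyperbolic outside a compact set, and it satisfies the curvature
bounds if $\vep_1$ was chosen small enough.

The three-dimensional example sits inside as the totally geodesic submanifold
$\{r=0\}$. By negative curvature, it contains all trapped geodesics, so (1) and
(2) are unchanged. Over $\Omega$ and for small $r$,
\[
\abs{d(\pm u+\log\cosh r)}_g^2=\frac1{\cosh^2r}+\tanh^2r=1.
\]
The graphs of these differentials form an embedded Lagrangian submanifold of
$S^*X$ containing $K$. Theorem~\ref{count.thm} again gives (3).

To obtain warped-product ends, write the metric near infinity in the form
\eqref{ah.metric}, and replace $g_\Sigma(x^2)$ by
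\[
g_\Sigma(0)+\theta(x/x_1-1)\bigl(g_\Sigma(x^2)-g_\Sigma(0)\bigr).
\]
Measured with respect to $g$, this change is $O(x_1^2)$ in $C^2$. For small
$x_1$ the curvature bounds persist and the level sets of $x$ remain strictly
convex. The trapped set and the metric near it are therefore unchanged, and the
same arguments apply.
\end{proof}

\end{document}
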